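\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\begin{document}

\title[Bounded generation and arithmeticity]{Bounded generation and arithmeticity for groups of $2\times 2$ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

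\begin{abstract}
A group has \emph{bounded generation} (BG) if it is a product of finitely many cyclic subgroups. We study whether this property forces a linear group to be arithmetic, and we answer the question completely for rational $2\times2$ matrices: \emph{a subgroup of $\GL_2(\QQ)$ with (BG) is either virtually solvable or, modulo scalars, commensurable with $\PSL_2(\ZZ[1/N])$ for some $N>1$}. The corresponding statement holds in the Hilbert modular group of every real quadratic field.

Both results come from a theorem over $\CC$: \emph{a subgroup of $\SL_2(\CC)$ that has (BG) and is not virtually solvable contains a non-discrete unipotent subgroup}. To prove it, we bound from below the height of a product with any number of semi-simple and unipotent factors, by combining a ping-pong argument with Evertse's inequality for sums of $S$-units. The same bound gives Baumslag's big powers lemma for $\SL_2$ in characteristic zero, elliptic elements included.
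\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A group $\Gamma$ has {\bf bounded generation} (BG) if
\begin{equation}\label{bg}
\Gamma=\langle\gamma_1\rangle\cdots\langle\gamma_m\rangle
\end{equation}
for some $\gamma_1,\dots,\gamma_m\in\Gamma$. Among linear groups that are far from solvable, the known examples come from arithmetic. Carter and Keller \cite{CK} proved (BG) for $\SL_n$, $n\ge3$, over rings of algebraic integers. The group $\SL_2(\cO_S)$ has (BG) whenever the ring of $S$-integers $\cO_S$ has infinitely many units, by work of Carter, Keller and Paige \cite{Morris} and of Morgan, Rapinchuk and Sury \cite{MRS}.

In the opposite direction, (BG) implies several properties typical of arithmetic groups of higher rank, such as rigidity of representations; see \cite{Rap,ALP,PS}. This leads to the following problem. It is the analogue for (BG) of Platonov's conjecture on rigid groups, which Bass and Lubotzky \cite{BL} disproved.

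\medskip\noindent
{\bf Question.} Let $G$ be an absolutely almost simple group over a number field $K$, and let $\Gamma\subset G(K)$ be Zariski-dense in the restriction of scalars of $G$ to $\QQ$. If $\Gamma$ has (BG), is it $S$-arithmetic for some $S$?
\medskip

To our knowledge the answer was unknown already for subgroups of $\SL_2(\ZZ[1/p])$. Two methods are available for disproving (BG) there, and neither covers all subgroups of infinite index. The first is bounded cohomology. It applies to non-elementary discrete subgroups of groups of rank one \cite{Fuj}, but a subgroup of $\SL_2(\ZZ[1/p])$ may be dense in both $\SL_2(\RR)$ and $\SL_2(\QQ_p)$. The Greenberg--Shalom hypothesis would force such a subgroup to have finite index, as shown by Brody, Fisher, Mj and van Limbeek \cite{BFMV}, but that hypothesis is unproved.

The second method is Diophantine. Corvaja, Rapinchuk, Ren and Zannier \cite{CRRZ} proved that a linear group of characteristic zero is virtually solvable if it has a presentation \eqref{bg} in which \emph{at most one} $\gamma_i$ is not semi-simple. Together with Demeio, they showed in \cite{CDRRZ} that it is virtually abelian if all the $\gamma_i$ are semi-simple. These results say nothing about presentations with two or more unipotent factors, which are the ones that occur in the arithmetic examples.

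Here we allow any number of unipotent factors. We settle the Question for $\SL_2$ and $\PGL_2$ over $\QQ$, and for subgroups of $\SL_2$ over some other rings. We do not settle it over all number fields or in higher dimension; see \S\ref{sec:open}.

\begin{theo}[Classification over $\QQ$]\label{thmQ}
A subgroup $\Gamma\subset\GL_2(\QQ)$ has (BG) if and only if it is finitely generated and one of the following holds:
\begin{enumerate}
\item $\Gamma$ is virtually solvable;
\item the image of $\Gamma$ in $\PGL_2(\QQ)$ is commensurable with $\PSL_2(\ZZ[1/N])$ for some integer $N>1$.
\end{enumerate}
\end{theo}

The other three-dimensional simple groups over $\QQ$ are anisotropic, and by \cite{CRRZ} they have no Zariski-dense subgroups with (BG). So the Question has a positive answer for every group of type $A_1$ over $\QQ$. The main part of Theorem \ref{thmQ} is case (a) of the next result.

\begin{theo}[Arithmeticity]\label{thmS}
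Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $K=\QQ$;
\item[(b)] $K$ is quadratic, and no prime number is invertible in $\cO_S$;
\item[(c)] $K$ is cubic with a complex place, and $\cO_S=\cO_K$.
\end{enumerate}
Let $\Gamma\subset\SL_2(\cO_S)$ be a subgroup that is not virtually solvable. Then $\Gamma$ has (BG) if and only if it is commensurable with $\SL_2(\cO_T)$ for a set of places $T$ with $V^K_\infty\subset T\subset S$ and $|T|\ge2$.
\end{theo}

\begin{exam}
Let $\Delta$ be $\SL_2(\ZZ[1/p])$, or the Hilbert modular group $\SL_2(\cO_K)$ of a real quadratic field. In both cases $|S|=2$. Hence a subgroup of $\Delta$ that is not virtually solvable has (BG) exactly when it has finite index.
\end{exam}

Behind these statements is an obstruction to (BG) that holds for arbitrary complex matrices.

\medskip\noindent
{\bf Definition.} A subgroup $\Gamma\subset\SL_2(\CC)$ has {\bf discrete cusps} if every subgroup of $\Gamma$ consisting of unipotent elements is discrete in $\SL_2(\CC)$. The group $\Gamma$ itself need not be discrete.

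\begin{theo}[Main obstruction]\label{thmC}
If $\Gamma\subset\SL_2(\CC)$ has (BG) and has discrete cusps, then $\Gamma$ is virtually solvable.
\end{theo}

\begin{rema}
Discrete groups have discrete cusps, and so do groups without non-trivial unipotent elements. Thus, for $\SL_2$, Theorem \ref{thmC} contains both the result of \cite{Fuj} and the anisotropic case of \cite{CRRZ}. The hypothesis cannot be dropped, as $\SL_2(\ZZ[1/p])$ shows.
\end{rema}

Theorem \ref{thmC} is deduced from a quantitative statement, Theorem \ref{thmH}: in a group with discrete cusps, a reduced word of bounded length has height comparable to that of its largest letter. As in Tits' ping-pong argument \cite{Tits}, we look at a place where some letter is expanding. Other letters may be elliptic at that place, and a product of these can bring an attracting point very close to a repelling one. The distance between the two points is a sum of $S$-units with small coefficients. By Evertse's inequality \cite{Ev}, which was applied to (BG) in \cite{CDRRZ}, this distance is either zero or too large to matter. It is not zero by the same statement for a shorter word, so the proof closes by induction on the length.

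The height estimate has a second consequence, which needs no assumption on the group generated. We prove it in the appendix.

\begin{theo}[Big powers]\label{thmB}
Let $k$ be a field of characteristic zero, and let $g_1,\dots,g_s\in\SL_2(k)$, $s\ge1$, have infinite order. Suppose that for $1\le j<s$ the matrices $g_j$ and $g_{j+1}$ have no common eigenvector over $\overline k$. Then there is $N$ such that
\[
g_1^{n_1}\cdots g_s^{n_s}\ne\pm I\qquad\text{whenever }|n_1|,\dots,|n_s|\ge N.
\]
\end{theo}

For free groups this type of statement goes back to Baumslag \cite{Bau}. It is known for hyperbolic elements of toral relatively hyperbolic groups \cite{KM}, and there are continuous versions for one-parameter groups \cite{KKM}. In Theorem \ref{thmB} the $g_j$ may be elliptic. For instance, they may be elements of $\mathrm{SU}(2)$ of infinite order such that consecutive ones do not commute.

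\bigskip\noindent
{\bf Notations and Conventions}
\begin{itemize}
\item[*] $K$ is a number field, and $S$ is a finite set of places containing the set $V^K_\infty$ of archimedean ones. We fix an embedding $K\subset\CC$ and call $v_0$ the corresponding place. When $K$ is enlarged, this is done inside $\CC$, and $S$ is replaced by the set of places above it.
\item[*] For vectors $x,y$ with two coordinates, $x\wedge y=x_1y_2-x_2y_1$. The point of $\PP^1$ defined by $x\neq0$ is written $[x]$.
\item[*] $E_{12}(a)$ and $E_{21}(a)$ are the upper and lower elementary matrices, and $\Gamma_\xi$ is the stabilizer in $\Gamma$ of a point $\xi\in\PP^1(\CC)$.
\item[*] In \S\ref{sec:dio}, \S\ref{sec:height} and the appendix we work with sequences, whose index is omitted. The letter $L$ denotes a sequence of positive reals tending to infinity, and $o(L)$, $O(L)$ refer to this limit. An object is {\it fixed} if it does not depend on the index.
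\item[*] We use freely that (BG) passes to quotients, to subgroups and overgroups of finite index (see \cite{Tav}), and to extensions by finitely generated central subgroups.
\end{itemize}

\section{Preliminaries on heights}

For a place $v$ of $K$, let $\|\cdot\|_v$ be normalized so that the product formula holds. Then $\|a+b\|_v\le4\max(\|a\|_v,\|b\|_v)$ at every place. If $z$ is a scalar, vector or matrix with entries in $\cO_S$, let $\|z\|_v$ be the maximum over its entries, and put
\[
h(z)=\max_{v\in S}\ \log\max(1,\|z\|_v).
\]
This agrees with the usual affine logarithmic height up to constant factors depending on $K$ and $S$. The following facts are immediate from Northcott's theorem and the product formula.

\begin{lemma}\label{lem:h}
\begin{enumerate}
\item Only finitely many $g\in\SL_2(\cO_S)$ have $h(g)$ below a given bound.
\item For $g,g'\in\SL_2(\cO_S)$ we have $h(gg')\le h(g)+h(g')+\log4$.
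\item For non-zero $a\in\cO_S$ we have $\prod_{v\in S}\|a\|_v\ge1$, with equality if $a$ is a unit. In particular $\log\|a\|_v\ge-|S|\,h(a)$ for all $v\in S$.
\end{enumerate}
\end{lemma}

Let $P\in\SL_2(\cO_S)$ have columns $e,e'$, so that $e\wedge e'=1$. Put $t(\lambda)=P\diag(\lambda,\lambda^{-1})P^{-1}$ and $u(\alpha)=PE_{12}(\alpha)P^{-1}$. Since $z=(z\wedge e')e+(e\wedge z)e'$ for every vector $z$, we have
\begin{equation}\label{tu}
t(\lambda)z=\lambda\,(z\wedge e')\,e+\lambda^{-1}(e\wedge z)\,e',\qquad
u(\alpha)z=z+\alpha\,(e\wedge z)\,e.
\end{equation}

\begin{defi}
An infinite subgroup $A\subset\SL_2(\cO_S)$ is {\bf admissible} if, for some $P$ as above, it has one of the following forms.
\begin{itemize}
\item[(T)] $A\subset\{t(\lambda):\lambda\in\cO_S^*\}$. We then put $F(A)=\{[e],[e']\}$.
\item[(U)] $A=\{u(\alpha):\alpha\in M\}$, where $M\subset\cO_S$ is an additive subgroup that is discrete in $\CC$. We then put $F(A)=\{[e]\}$.
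\end{itemize}
In both cases $F(A)$ is the set of fixed points of $A$ in $\PP^1$.
\end{defi}

\begin{lemma}\label{lem:letters}
Let $A$ be admissible. With implied constants depending on $A$, we have
\begin{align*}
h(t(\lambda))&=\max_{v\in S}\big|\log\|\lambda\|_v\big|+O(1)&&\text{in case {\rm(T)}},\\
h(u(\alpha))&\le2\log\max(1,\|\alpha\|_{v_0})+O(1)&&\text{in case {\rm(U)}}.
\end{align*}
\end{lemma}

\begin{proof}
Conjugation by $P$ changes heights by $O(1)$, which gives the first formula. In case (U), the group $M$ has a basis of at most two elements that are linearly independent over $\RR$. The integer coordinates of $\alpha$ in this basis are $O(|\alpha|)$. Hence $\|\alpha\|_v\ll\max(1,|\alpha|)^2$ for every $v\in S$, while $\|\alpha\|_{v_0}$ is $|\alpha|$ or $|\alpha|^2$.
\end{proof}

The second formula is the reason for the discreteness assumption. It says that all unipotent elements of large height are large at the \emph{same} place $v_0$.

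\section{The Diophantine input}\label{sec:dio}

We need the following consequence of the Subspace Theorem; see \cite{Ev} or \cite[Proposition 6.2.1]{EG}.

\begin{theo}[Evertse]\label{evertse}
Let $k\ge1$, $v\in S$ and $\varepsilon>0$. There is $C>0$ such that, for all $z_1,\dots,z_k\in\cO_S$ with no vanishing non-empty subsum,
\[
\|z_1+\cdots+z_k\|_v\prod_{w\in S}\|z_1\cdots z_k\|_w\ \ge\ C\,\max_i\|z_i\|_v\,\Big(\prod_{w\in S}\max_i\|z_i\|_w\Big)^{-\varepsilon}.
\]
\end{theo}

In \cite[\S3]{CDRRZ} this is applied to sums of $S$-units. We need the variant that allows coefficients of small height. Variants of this kind are standard; compare \cite{CZ}.

\begin{lemma}\label{lem:dio}
Fix $k\ge1$ and $v\in S$. Let $D=\beta_1\eta_1+\cdots+\beta_k\eta_k$ be a sequence of non-zero sums, where $\beta_i\in\cO_S$ and $\eta_i\in\cO_S^*$ satisfy
\[
h(\beta_i)=o(L),\qquad h(\eta_i)=O(L),\qquad \log\|\eta_i\|_v=o(L).
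\]
Then $\log\|D\|_v\ge-o(L)$.
\end{lemma}

\begin{proof}
Put $z_i=\beta_i\eta_i$. For each term of the sequence, choose a minimal set $J$ with $\sum_{i\in J}z_i=D$. Then $J$ is non-empty and no non-empty subsum over $J$ vanishes. In particular $\beta_i\ne0$ for $i\in J$. By Lemma \ref{lem:h}(3), and for a suitable constant $B$,
\[
\prod_{w\in S}\prod_{i\in J}\|z_i\|_w\le e^{o(L)},\qquad
\max_{i\in J}\|z_i\|_v\ge e^{-o(L)},\qquad
\prod_{w\in S}\max_{i\in J}\|z_i\|_w\le e^{BL}.
\]
There are only $k$ possible values of $|J|$. So Theorem \ref{evertse} gives $\liminf L^{-1}\log\|D\|_v\ge-B\varepsilon$ for every $\varepsilon>0$.
\end{proof}

\section{Generalities about groups with discrete cusps}

We first show that (BG) brings us into a number field. This is a known type of rigidity statement. We derive it from the theorem of Ab\'ert, Lubotzky and Pyber \cite{ALP}: \emph{a group with (BG) that is linear over a field of positive characteristic is virtually abelian}. Recall that two elements of $\SL_2$ over an algebraically closed field have a common eigenvector if and only if their commutator has trace $2$.

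\begin{lemma}\label{lem:alg}
Let $\Gamma\subset\SL_2(\CC)$ have (BG) and not be virtually solvable. Then a conjugate of $\Gamma$ lies in $\SL_2(\cO_S)$ for some $K\subset\CC$ and some $S$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is Zariski-dense in $\SL_2$. So it contains elements $g$ with $\tr g\neq\pm2$, and for each such $g$ there is $b\in\Gamma$ whose four entries in an eigenbasis of $g$ are non-zero. Then $g$ and $g'=bgb^{-1}$ have no common eigenvector, so $\delta=\tr[g,g']-2\ne0$.

Suppose that $\tau=\tr g$ is transcendental. Let $R\supset\ZZ[\tau]$ be the finitely generated ring generated by the entries of $\Gamma$. By \cite[Proposition 5.23]{AM}, there is a non-zero $f\in\ZZ[\tau]$ with the following property: every homomorphism from $\ZZ[\tau]$ to an algebraically closed field that does not kill $f$ extends to a homomorphism of $R$ that does not kill $\delta$. Apply this to the natural map $\ZZ[\tau]\to\overline{\mathbb F_p(\tau)}$, for a prime $p$ not dividing $f$. The images of $g$ and $g'$ have transcendental eigenvalues and no common eigenvector. Their $n$-th powers have distinct eigenvalues and the same eigenvectors as before, so they do not commute for any $n\ge1$. Thus the image of $\Gamma$ is not virtually abelian, contrary to \cite{ALP}.

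So all traces are algebraic. After conjugating, $g$ is diagonal and $b_{12}=1$. For any $\gamma\in\Gamma$, the entries $\gamma_{11},\gamma_{22}$ are algebraic, because $\tr\gamma$ and $\tr g\gamma$ are. In particular $b_{21}=b_{11}b_{22}-1$ is algebraic, and it is non-zero. The identities
\[
(\gamma b)_{11}=\gamma_{11}b_{11}+\gamma_{12}b_{21},\qquad(b\gamma)_{11}=b_{11}\gamma_{11}+\gamma_{21}
\]
show that $\gamma_{12}$ and $\gamma_{21}$ are algebraic too. Finite generation now provides $K$ and $S$.
\end{proof}

Call $\Gamma$ {\bf neat} if no root of unity other than $1$ is an eigenvalue of an element of $\Gamma$. Every subgroup of $\SL_2(\cO_S)$ has a neat subgroup of finite index. Indeed, $K$ contains only finitely many numbers $\zeta+\zeta^{-1}\ne2$ with $\zeta$ a root of unity, and it suffices to reduce modulo a prime of $\cO_S$ at which none of them is congruent to $2$.

\begin{lemma}\label{lem:stab}
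Let $\Gamma\subset\SL_2(\CC)$ be neat with discrete cusps, and let $A=\Gamma_\xi$ be non-trivial.
\begin{enumerate}
\item The group $A$ is either unipotent or diagonalizable. All its non-trivial elements have the same set $F(A)$ of fixed points in $\PP^1(\CC)$.
\item If $A'$ is another non-trivial stabilizer and $F(A)\cap F(A')\ne\varnothing$, then $A=A'$.
\item The group $A$ is its own normalizer in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $A$ is upper triangular. Its unipotent elements form a group $E_{12}(M)$ with $M\subset\CC$ discrete. Suppose that $M\ne0$, and let an element of $A$ have diagonal entries $\lambda,\lambda^{-1}$. Then $\lambda^2M=M$. So $|\lambda|=1$, and $\lambda^2$ permutes the finitely many shortest non-zero elements of $M$. Hence $\lambda$ is a root of unity, and $\lambda=1$ by neatness. Thus $A$ is unipotent.

If $M=0$, then $A$ is abelian, since its commutators are unipotent. Its non-trivial elements have distinct eigenvalues, so they all have the same two eigenlines.

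(2) If $\eta\in F(A)$, then $A\subset\Gamma_\eta$. By (1) applied to $\Gamma_\eta$, every element of $\Gamma_\eta$ fixes $\xi$. So $A=\Gamma_\eta$ for each $\eta\in F(A)$, and likewise for $A'$.

(3) An element normalizing $A$ permutes $F(A)$. If it exchanged two points, it would have eigenvalues $\pm\sqrt{-1}$, which neatness excludes. So it fixes $\xi$.
\end{proof}

\section{The height of a product}\label{sec:height}

A sequence $g\in\SL_2(\cO_S)$ is {\bf small} if $h(g)=o(L)$. It is {\bf large} if $h(g)/L$ tends to a finite positive limit. By Lemma \ref{lem:h}(2), a product of a fixed number of small sequences is small. The next proposition is the core of the paper.

\begin{prop}[Non-cancellation]\label{prop:key}
Fix $s\ge0$, admissible groups $A_1,\dots,A_s$, and non-zero vectors $x,y\in\cO_S^2$. Put
\[
F_0=\{[x]\},\qquad F_j=F(A_j)\quad(1\le j\le s),\qquad F_{s+1}=\{[y]\}.
\]
Let $a_j\in A_j$ be large sequences and let $c_0,\dots,c_s\in\SL_2(\cO_S)$ be small sequences. Suppose that all terms satisfy
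\begin{equation}\label{transv}
F_j\cap c_jF_{j+1}=\varnothing\qquad(0\le j\le s).
\end{equation}
Then, along a subsequence,
\[
D=x\wedge(c_0\,a_1\,c_1\cdots a_s\,c_s\,y)
\]
is non-zero. If $s\ge1$, there are moreover $v\in S$ and $\kappa>0$ such that $\|D\|_v\ge e^{\kappa L}$ along this subsequence.
\end{prop}

\begin{proof}
We use induction on $s$. For $s=0$ the assertion is \eqref{transv}. Let $s\ge1$.

\smallskip\noindent
{\bf Choice of the place.} Write $a_j=t_j(\lambda_j)$ or $a_j=u_j(\alpha_j)$, according to the type of $A_j$. Pass to a subsequence along which all the ratios $L^{-1}\log\|\lambda_j\|_w$ (for $w\in S$) and $L^{-1}\log\|\alpha_j\|_{v_0}$ converge. By Lemma \ref{lem:letters}, the limit for each $\alpha_j$ is positive, and each $\lambda_j$ has a non-zero limit at some $w$.

If some $A_j$ has type (U), take $v=v_0$. Otherwise take a place $v$ at which the limit for $\lambda_1$ is non-zero. Call $a_j$ \emph{passive} if it has type (T) and $\log\|\lambda_j\|_v=o(L)$. Call it \emph{active} otherwise. By the choice of $v$, at least one $a_j$ is active.

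\smallskip\noindent
{\bf The leading term.} By \eqref{tu}, each active $a_j$ can be written as
\begin{equation}\label{active}
a_jz=\mu_j\,(q_j\wedge z)\,r_j+R_jz.
\end{equation}
Here $q_j,r_j\in\cO_S^2$ are fixed vectors with $[q_j],[r_j]\in F_j$, the matrices $R_j$ are bounded at $v$, and $\log\|\mu_j\|_v=\kappa_jL+o(L)$ with $\kappa_j>0$. Explicitly, the triple $(\mu_j,q_j,r_j)$ is
\[
(\alpha_j,e,e),\qquad(-\lambda_j,e',e),\qquad\text{or}\qquad(\lambda_j^{-1},e,e'),
\]
according as $a_j$ is unipotent, $\|\lambda_j\|_v\to\infty$, or $\|\lambda_j\|_v\to0$.

Let $j_1<\dots<j_k$ be the active indices, and write
\[
c_0a_1\cdots a_sc_s=W_0\,a_{j_1}W_1\cdots a_{j_k}W_k.
\]
Each $W_i$ is a product of small and passive factors, so $\|W_i\|_v\le e^{o(L)}$. Put $j_0=0$, $j_{k+1}=s+1$, $q_0=x$ and $r_{s+1}=y$. Substituting \eqref{active} gives
\begin{equation}\label{expand}
D=\mu_{j_1}\cdots\mu_{j_k}\,D_0D_1\cdots D_k+D',\qquad D_i=q_{j_i}\wedge W_i\,r_{j_{i+1}}.
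\end{equation}
The remainder $D'$ is a sum of $2^k-1$ terms, in each of which at least one $\mu_{j_i}$ is missing. With $\kappa'=\kappa_{j_1}+\cdots+\kappa_{j_k}$, we therefore have
\begin{equation}\label{rem}
\|D'\|_v\le\exp\big((\kappa'-\min_i\kappa_{j_i})L+o(L)\big).
\end{equation}

\smallskip\noindent
{\bf The factors $D_i$.} Each $D_i$ has the same form as $D$, with fewer than $s$ large factors. It satisfies \eqref{transv}, because $[q_{j_i}]\in F_{j_i}$ and $[r_{j_{i+1}}]\in F_{j_{i+1}}$. By induction, we may pass to a subsequence along which all the $D_i$ are non-zero.

The large factors in $W_i$ are passive. By \eqref{tu}, each of them has the form $\lambda_jQ_j+\lambda_j^{-1}Q_j'$, with fixed matrices $Q_j,Q_j'$ over $\cO_S$. Expanding, we find that $D_i$ is a sum of a fixed number of terms $\beta\eta$. In each term, $\beta\in\cO_S$ has height $o(L)$, and $\eta$ is a product of the units $\lambda_j^{\pm1}$ of passive factors. Thus $h(\eta)=O(L)$ and $\log\|\eta\|_v=o(L)$. Lemma \ref{lem:dio} gives $\log\|D_i\|_v\ge-o(L)$.

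So the first term of \eqref{expand} has absolute value at least $e^{\kappa'L-o(L)}$ at $v$. By \eqref{rem}, the same is true of $D$. We may take $\kappa=\kappa'/2$, after discarding finitely many terms.
\end{proof}

\begin{coro}\label{cor:key}
Let $s\ge1$, let $a_j\in A_j$ be large and let $c_0,\dots,c_s$ be small. If $F(A_j)\cap c_jF(A_{j+1})=\varnothing$ for $1\le j<s$, then $c_0a_1c_1\cdots a_sc_s$ is not small.
\end{coro}

\begin{proof}
Each $F(A_j)$ has at most two points. So, along a subsequence, \eqref{transv} also holds for $j=0$ and $j=s$, with $x$ and $y$ chosen among $(1,0)$, $(0,1)$, $(1,1)$. Proposition \ref{prop:key} shows that the product has height at least $\kappa L-O(1)$ along a further subsequence.
\end{proof}

\begin{rema}
The condition on fixed points is needed. With $P=I$ we have $t(p^n)\,u(1)\,t(p^{-n})\,u(-p^{2n})=I$ for all $n$.
\end{rema}

We now apply this inside a group $\Gamma$. Let $X\subset\Gamma$ be a finite set and let $A_1,\dots,A_r$ be subgroups. A {\bf word} is a finite sequence of letters $g_1,\dots,g_m$, each assigned to one of the sets $X,A_1,\dots,A_r$ that contains it. The word is {\bf reduced} if there are no indices $i<j$ such that $g_i$ and $g_j$ are assigned to the same $A_k$ and $g_{i+1}\cdots g_{j-1}\in A_k$. (The empty product is $1$.) This is a form of the ``no backtracking'' condition used for relatively hyperbolic groups \cite{Osin}. A shortest word with a given product is reduced, since otherwise $g_i\cdots g_j$ could be replaced by a single letter.

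\begin{theo}[Main height estimate]\label{thmH}
Let $\Gamma\subset\SL_2(\cO_S)$ be neat with discrete cusps, and let $X\subset\Gamma$ be finite. Let $A_1,\dots,A_r$ be stabilizers in $\Gamma$ of points of $\PP^1(K)$. Assume that they are admissible and pairwise non-conjugate in $\Gamma$. Then for every $m$ there is $C>0$ such that all reduced words of length at most $m$ satisfy
\[
\max_ih(g_i)\le C\,\big(h(g_1g_2\cdots)+1\big),
\]
where $g_1g_2\cdots$ is the product of the letters.
\end{theo}

\begin{proof}
Otherwise there is a sequence of reduced words of a fixed length such that $L=\max_ih(g_i)$ tends to infinity and the product is small. Pass to a subsequence along which the assignment of the letters is constant and every ratio $h(g_i)/L$ converges. Each letter is then large or small. At least one is large, and those assigned to $X$ are small.

Write the product as $c_0a_1c_1\cdots a_sc_s$, where the $a_j$ are the large letters and the $c_j\in\Gamma$ are the products of the small letters around them. Let $1\le j<s$, and let $a_j$ and $a_{j+1}$ be assigned to $A_k$ and $A_l$. Suppose that $F(A_k)$ meets $c_jF(A_l)$ for some term of the sequence. Then $A_k=c_jA_lc_j^{-1}$ by Lemma \ref{lem:stab}(2). Hence $k=l$, and $c_j\in A_k$ by Lemma \ref{lem:stab}(3). This is impossible in a reduced word. So Corollary \ref{cor:key} applies and the product is not small, a contradiction.
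\end{proof}

\section{From a non-discrete cusp to arithmeticity}\label{sec:arith}

This section does not involve (BG). We assume that $(K,S)$ is as in Theorem \ref{thmS}, and in case (c) we choose the embedding $K\subset\CC$ to be non-real.

\begin{lemma}\label{lem:module}
Let $M\subset\cO_S$ be an additive subgroup that is not discrete in $\CC$. Then $M\supset n\cO_T$ for some integer $n\ge1$ and some $T$ with $V^K_\infty\subset T\subset S$ and $|T|\ge2$.
\end{lemma}

\begin{proof}
We first show that $M$ spans $K$ over $\QQ$. This is clear in case (a).

In case (b), suppose that $M$ has rank one, and take $0\ne a\in M$. Above every prime number there is a place outside $S$. So the $p$-adic valuations of the rational numbers in $a^{-1}M$ are bounded below for each $p$, and non-negative for almost all $p$. Hence $M$ is cyclic, and therefore discrete, a contradiction.

In case (c), $M$ is finitely generated and $K\cap\RR=\QQ$. Two elements of $K$ that are linearly independent over $\QQ$ are therefore linearly independent over $\RR$. So $M$ would be discrete if its rank were at most two.

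Thus $M\supset n\cO_K$ for some $n\ge1$. If $K$ is real quadratic or cubic, we take $T=V^K_\infty$.

Now let $K$ be $\QQ$ or imaginary quadratic. Then $n\cO_K$ is discrete, so $M/n\cO_K$ is infinite. The finite places $\fp\in S$ lie above distinct primes $p$ and satisfy $K_\fp=\QQ_p$. The group $\cO_S/n\cO_K$ is the direct sum of a finite group and of the groups $K_\fp/n\cO_\fp\cong\QQ_p/\ZZ_p$ for these $\fp$. An infinite subgroup of such a sum contains one of the summands $K_\fp/n\cO_\fp$. The preimage of this summand in $\cO_S$ is $n\cO_T$, with $T=V^K_\infty\cup\{\fp\}$.
\end{proof}

The next lemma is known (compare Venkataramana \cite{Ven}) and holds for any $K$. We recall the short proof.

\begin{lemma}\label{lem:between}
Let $V^K_\infty\subset T\subset S$, and let $\Gamma\subset\SL_2(\cO_S)$ contain a subgroup of finite index in $\SL_2(\cO_T)$, where $|T|\ge2$. Then $\Gamma$ is commensurable with $\SL_2(\cO_{T'})$ for some $T'$ with $T\subset T'\subset S$.
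\end{lemma}

\begin{proof}
Let $T'$ consist of $T$ and of the places of $S$ at which $\Gamma$ is unbounded. Then $\Gamma'=\Gamma\cap\SL_2(\cO_{T'})$ has finite index in $\Gamma$. Put
\[
H=\prod_{v\in T'\setminus T}\SL_2(K_v),\qquad H_0=\prod_{v\in T'\setminus T}\SL_2(\cO_v).
\]
By strong approximation, $\SL_2(\cO_T)$ is dense in $H_0$. So the closure $H'$ of $\Gamma'$ in $H$ is open.

An open unbounded subgroup of $\SL_2(K_v)$ is the whole group, by a theorem of Tits (see \cite{Prasad}). Hence $H'$ projects onto each factor. Its intersection with a factor is then an open normal subgroup of that factor, so it is the whole factor. Thus $H'=H$, and $H=\Gamma'H_0$. It follows that $\SL_2(\cO_{T'})=\Gamma'\,\SL_2(\cO_T)$. So the index of $\Gamma'$ in $\SL_2(\cO_{T'})$ equals that of $\Gamma'\cap\SL_2(\cO_T)$ in $\SL_2(\cO_T)$, which is finite.
\end{proof}

\begin{prop}\label{prop:arith}
Let $\Gamma\subset\SL_2(\cO_S)$ be non-solvable and contain a unipotent subgroup that is not discrete in $\SL_2(\CC)$. Then $\Gamma$ is commensurable with $\SL_2(\cO_{T'})$ for some $T'$ with $V^K_\infty\subset T'\subset S$ and $|T'|\ge2$.
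\end{prop}

\begin{proof}
The unipotent subgroup fixes a point $\xi\in\PP^1(K)$. Take $\gamma\in\Gamma$ with $\gamma\xi\ne\xi$, and $c\in\SL_2(K)$ with $c\infty=\xi$ and $c0=\gamma\xi$. Then $c^{-1}\Gamma c$ contains $E_{12}(M)$ and $E_{21}(bM)$, where $b\in K^*$ and $M\subset K$ is not discrete. Moreover $dM\subset\cO_S$ for some integer $d\ge1$. By Lemma \ref{lem:module} applied to $dM$, there is $T\subset S$ with $|T|\ge2$ such that $M$ and $bM$ both contain a non-zero ideal $\mathfrak a$ of $\cO_T$.

We now use the theorem of Vaserstein \cite{Vas}, as corrected by Liehl \cite{Liehl}: \emph{if $\cO_T^*$ is infinite and $\mathfrak a\ne0$, then $E_{12}(\mathfrak a)$ and $E_{21}(\mathfrak a)$ generate a subgroup of finite index in $\SL_2(\cO_T)$}. Since $c$ commensurates $\SL_2(\cO_T)$, the group $\Gamma$ also contains a subgroup of finite index in $\SL_2(\cO_T)$. Lemma \ref{lem:between} concludes the proof.
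\end{proof}

\section{Proofs of the main results}

As in \cite{CRRZ}, we test a presentation \eqref{bg} against the powers of a generic element. The existence theorem of Prasad and Rapinchuk \cite{PR} (see also \cite[\S3]{CRRZ}) says the following for $\SL_2$: \emph{a finitely generated Zariski-dense subgroup of $\SL_2(K)$ contains an element of infinite order whose eigenvalues do not lie in $K$}.

\begin{proof}[Proof of Theorem \ref{thmC}]
Suppose that $\Gamma$ has (BG) and discrete cusps, and is not virtually solvable. These properties are preserved by conjugation and by passage to subgroups of finite index. By Lemma \ref{lem:alg} and the remark after it, we may assume that $\Gamma\subset\SL_2(\cO_S)$ is neat. Fix a presentation \eqref{bg} with all $\gamma_i\ne1$. Enlarge $K$ so that it contains the eigenvalues of the $\gamma_i$.

Each $\gamma_i$ lies in the stabilizer of a point of $\PP^1(K)$. Let $A_1,\dots,A_r$ represent the $\Gamma$-conjugacy classes of these stabilizers. Choose $x_i\in\Gamma$ such that $x_i^{-1}\gamma_ix_i$ lies in one of the $A_k$, and put $X=\{x_1^{\pm1},\dots,x_m^{\pm1}\}$. By \eqref{bg}, every element of $\Gamma$ is the product of a word of length at most $3m$. Taking a shortest word, we may assume that it is reduced.

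Choose $g\in\Gamma$ of infinite order with eigenvalues outside $K$. Let $A_0$ be the stabilizer in $\Gamma$ of one of its fixed points. The conjugates of $A_1,\dots,A_r$ fix points of $\PP^1(K)$, and $g$ does not. So $A_0$ is not conjugate in $\Gamma$ to any of them.

Now enlarge $K$ again so that it contains the eigenvalues of $g$. By Lemma \ref{lem:stab}(1), each of $A_0,\dots,A_r$ is conjugate, by an element of $\SL_2(K)$, to a diagonal group or to a discrete upper unipotent group. Enlarge $S$ so that these conjugating matrices lie in $\SL_2(\cO_S)$. Then $A_0,\dots,A_r$ are admissible.

For $n\ge1$, represent $g^{-n}$ by a reduced word of length at most $3m$ in $X,A_1,\dots,A_r$. Place the letter $g^n$, assigned to $A_0$, in front of it. The new word is reduced, because it has only one letter assigned to $A_0$. Its length is at most $3m+1$ and its product is $1$. Theorem \ref{thmH}, applied to $A_0,\dots,A_r$, gives $h(g^n)\le C$ with $C$ independent of $n$. Since $g$ has infinite order, this contradicts Lemma \ref{lem:h}(1).
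\end{proof}

\begin{proof}[Proof of Theorem \ref{thmS}]
If $|T|\ge2$, then $\cO_T^*$ is infinite and $\SL_2(\cO_T)$ has (BG) by \cite[Corollary 1.2]{MRS}. So does every group commensurable with it.

Conversely, suppose that $\Gamma$ has (BG). Embed $K$ in $\CC$ as in \S\ref{sec:arith}. By Theorem \ref{thmC}, $\Gamma$ contains a non-discrete unipotent subgroup, and Proposition \ref{prop:arith} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmQ}]
Suppose that $\Gamma$ has (BG) and is not virtually solvable. It is finitely generated, so its elements with square determinant form a subgroup $\Gamma_1$ of finite index. The image of $\Gamma_1$ in $\PGL_2(\QQ)$ lies in $\PSL_2(\QQ)$. Let $\Delta$ be the preimage of this image in $\SL_2(\QQ)$. Then $\Delta$ has (BG), is not virtually solvable, and lies in $\SL_2(\cO_S)$ for some finite $S$. By Theorem \ref{thmS}(a), it is commensurable with $\SL_2(\ZZ[1/N])$ for some $N>1$. This gives (2).

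Conversely, let $\Gamma$ be finitely generated. Its scalar matrices form a subgroup of a group of $S$-units, so they form a finitely generated central subgroup. In case (2), the quotient has (BG) by \cite{MRS}, and hence so does $\Gamma$. In case (1), we use that a finitely generated solvable subgroup of $\GL_n(\QQ)$ is minimax, and that finitely generated solvable minimax groups have (BG) by Kropholler \cite{Kro}.
\end{proof}

\begin{rema}
The constant $C$ in Theorem \ref{thmH} is ineffective, because the constant in Theorem \ref{evertse} is. The same applies to $N$ in Theorem \ref{thmB}. In particular, the proof shows that only finitely many powers of $g$ lie in a given product of cyclic subgroups, but it does not bound their exponents.
\end{rema}

\section{A remaining question}\label{sec:open}

Theorem \ref{thmC} holds over every number field. The restrictions on $(K,S)$ in Theorem \ref{thmS} are used only in Lemma \ref{lem:module}. For other pairs, a non-discrete additive subgroup of $\cO_S$ need not span $K$. Vaserstein's theorem then does not apply to it. Proposition \ref{prop:key} does not apply either, since an element of such a subgroup can have large height and be small at $v_0$. The following is a simple case that our method leaves open.

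\medskip\noindent
{\bf Question.} Let $p$ be a prime and let $\theta$ be an algebraic integer of degree at least $2$. Let $\Gamma$ be generated by $E_{12}(1)$, $E_{21}(\theta)$ and $\diag(p,p^{-1})$. If $\Gamma$ has (BG), must it be $S$-arithmetic?

\appendix
\section{The big powers lemma}

\begin{proof}[Proof of Theorem \ref{thmB}]
{\bf Reduction to a number field.} Let $R$ be the $\QQ$-algebra generated by the entries of the $g_j$. By Noether normalization, $R$ is generated by finitely many elements, say $d$, as a module over a polynomial subring $R_0$. There is an integer $\ell\ge1$ such that every element of finite order in $\SL_2$, over any number field of degree at most $d$, has order dividing $\ell$.

Let $\rho\in R$ be the product of the elements $\tr[g_j,g_{j+1}]-2$ and of one non-zero entry of each $g_j^\ell-I$. Then $\rho\ne0$, so $\rho R\cap R_0$ contains a non-zero polynomial. Choose a rational point at which this polynomial does not vanish, and a maximal ideal of $R$ above that point. Its residue field $K$ has degree at most $d$, and $\rho$ has non-zero image in $K$. So the images of the $g_j$ in $\SL_2(K)$ satisfy the hypotheses of the theorem, and it suffices to prove it for them.

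Replace $g_j$ by $-g_j$ if $\tr g_j=-2$. After enlarging $K$ and $S$, each $\langle g_j\rangle$ is an admissible subgroup of $\SL_2(\cO_S)$, because a cyclic subgroup of $\CC$ is discrete. Let $F_j$ be its set of fixed points.

\smallskip\noindent
{\bf Induction on the length.} We prove the following by induction on $s\ge0$. Let $x,y\in\cO_S^2$ be non-zero, put $F_0=\{[x]\}$ and $F_{s+1}=\{[y]\}$, and suppose that $F_j\cap F_{j+1}=\varnothing$ for $0\le j\le s$. Then
\begin{equation}\label{claim}
x\wedge g_1^{n_1}\cdots g_s^{n_s}\,y\ne0\quad\text{as soon as all the $|n_j|$ are large enough.}
\end{equation}

This is clear for $s=0$. Let $s\ge1$, and suppose that the expression vanishes along a sequence with $\min_j|n_j|\to\infty$. Then $L=\max_jh(g_j^{n_j})$ tends to infinity. Along a subsequence, each factor $g_j^{n_j}$ is large or small. Let $j_1<\dots<j_k$ be the indices of the large ones, so that $k\ge1$. Put $j_0=0$ and $j_{k+1}=s+1$. For $0\le i\le k$, let $c_i$ be the product of the factors $g_j^{n_j}$ with $j_i<j<j_{i+1}$.

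Each $c_i$ is small. It has fewer than $s$ factors, and their exponents tend to infinity in absolute value. Apply the induction hypothesis to $c_i$, with $x$ and $y$ running over representatives of the points of $F_{j_i}$ and $F_{j_{i+1}}$. This gives $F_{j_i}\cap c_iF_{j_{i+1}}=\varnothing$ for all but finitely many terms. By Proposition \ref{prop:key}, the expression in \eqref{claim} is non-zero along a subsequence, a contradiction.

Finally, take $x=y$ with $[x]\notin F_1\cup F_s$. Then \eqref{claim} says that $g_1^{n_1}\cdots g_s^{n_s}$ does not fix $[x]$, so it is not scalar.
\end{proof}

\end{document}
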